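# Convex surfaces of least projective area

Claude

*Autonomous unpublished manuscript*

**Summary.** We solve the Plateau problem for convex projectively minimal surfaces in $\mathbb{RP}^3$, for arbitrary boundary data on an ovaloid and with smoothness up to the boundary. We also show that a reductive, convex cocompact representation of a surface group in $\mathrm{SL}(4,\mathbb R)$ preserves an analytic convex surface of least projective area for each of its two ends. Both results come from a compactness theorem for convex surfaces of bounded projective area that needs no smallness hypothesis.

## 1. Introduction

Willmore surfaces are studied by two methods. Their conformal Gauss maps are harmonic, which makes them an integrable system. They can also be produced by minimization, either as closed surfaces [29] or with prescribed boundary [26]. Projective differential geometry has its own Willmore functional, introduced by Thomsen [30]. Ferapontov [10] showed that its critical points form an integrable system, and Burstall and Hertrich-Jeromin [4] explained this by proving that a surface is critical exactly when its congruence of Lie quadrics is harmonic. In this paper we develop the second method for this functional.

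We first recall the functional. Let $\mathfrak f:M^2\to\mathbb{RP}^3$ have definite second fundamental form, and let $z$ be a conformal coordinate for that form. Any lift to $\mathbb R^4$ satisfies
$$\mathfrak f_{zz}=*\,\mathfrak f_z+p\,\mathfrak f_{\bar z}+*\,\mathfrak f ,$$
where $*$ stands for coefficients we do not need. The *projective area* is
$$L=16\int_M|p|^2\,d^2z .$$
Up to a constant factor this is the functional $L_{\rm proj}$ of [4]. It is invariant under projective transformations, and its critical points are the *projectively minimal surfaces*. They solve an elliptic equation of order six.

Little is known about these surfaces in the large. Affine spheres are examples [3], and closed convex examples are ellipsoids (Sasaki [25], see also Pogorelov [23]). The functional reappears in Marugame's renormalized volume of convex domains [19]. Loop group constructions such as [14] give local solutions, but do not control convexity or boundary values. The existence theory of harmonic maps does not apply, because the space of quadrics has an indefinite metric. We know of no general existence theorem.

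Call a simply connected surface in $\mathbb{RP}^3$ *convex* if its second fundamental form is definite and each tangent plane meets it only at the point of contact. A compact convex surface is an *ovaloid*. Our first result solves the Plateau problem, with the three boundary conditions appropriate to an equation of order six.

**1. Theorem.** *Let $O$ be a smooth ovaloid and $\Sigma_0\subset O$ a compact domain with smooth, non-empty boundary. Among all surfaces $\Sigma$ for which $(O\setminus\Sigma_0)\cup\Sigma$ is an ovaloid of class $C^2\cap W^{3,2}$, there is one of least projective area. It is smooth up to its boundary, real analytic in its interior, and projectively minimal.*

The second result concerns surfaces without boundary. Let $S$ be a closed oriented surface of genus at least two, $\Gamma=\pi_1S$, and $\rho:\Gamma\to\mathrm{SL}(4,\mathbb R)$ a representation. A convex surface is oriented by its convex side. We call it a *$\rho$-surface* if it is the image of $\tilde S$ under a $\rho$-equivariant, orientation-preserving homeomorphism. Its area then means the area of the quotient.

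Let $\ell(\gamma)$ be the logarithm of the ratio of the largest to the smallest modulus of an eigenvalue of $\rho(\gamma)$. We call $\rho$ *displacing* if, for each $c$, only finitely many conjugacy classes have $\ell(\gamma)\le c$. We call $\rho$ *reductive* if it is completely reducible.

**2. Theorem.** *Let $\rho$ be reductive and displacing. If there is a $\rho$-surface at all, then there is one of least projective area. It is real analytic and projectively minimal.*

By [4], the Lie quadrics of this surface form an equivariant conformal harmonic map. So Theorem 2 is a counterpart, for a pseudo-Riemannian target, of the existence theorems of Corlette [7] and Labourie [16]. It applies to both ends of every reductive convex cocompact representation. For quasi-Fuchsian groups it returns the conformal boundary, and for convex projective surfaces it returns the affine sphere of Cheng and Yau.

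Both theorems rest on the following one. Here $D_r\subset\mathbb C$ is the disc of radius $r$.

**3. Theorem.** *Let $\mathfrak f_k:D_{R_k}\to\mathbb{RP}^3$ be conformally parametrized smooth convex surfaces, with $R_k\to R\in(0,\infty]$. Suppose that their projective areas on $D_r$ are bounded for each $r<R$. Then there are $A_k\in\mathrm{SL}(4,\mathbb R)$ such that a subsequence of $A_k\mathfrak f_k$ converges locally uniformly on $D_R$ to an embedding. In an affine chart these surfaces are graphs of functions which converge in $W^{2,q}_{\rm loc}$, and the inverses of their Hessians converge in $L^q_{\rm loc}$, for all $q<\infty$.*

The idea is to regard the Hessian of a convex graph as a map into the symmetric space $\mathbb R\times\mathbb H^2$. In Section 2 we show that its Dirichlet energy is $4L$ up to a null Lagrangian. In Section 3 we bound the conformal factor of the Hessian metric, following the use of Wente's inequality [33] by Müller–Šverák [22] and Hélein [13]. Their Gauss maps have compact targets, and their estimates require the energy to lie below a threshold. Our target is non-positively curved, and there is no threshold.

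In Section 4 we adapt Simon's comparison argument [29] to minimizing sequences of convex functions. Section 5 contains the proofs of Theorems 1 and 2, and Section 6 treats particular representations. Our formulation of the boundary problem is modelled on the affine Plateau problem of Trudinger and Wang [32].

We make no claim of uniqueness. Nor do we treat negatively curved surfaces or Lie sphere geometry, where the Lagrangian has no sign and the equation is hyperbolic.

## 2. Convex surfaces and their Hessians

Let $\mathfrak f$ be convex, and lift it and its dual surface $\mathfrak f^*$ to $\mathbb R^4$ and $(\mathbb R^4)^*$. The function $\langle\mathfrak f^*(a),\mathfrak f(b)\rangle$ has no zero off the diagonal, so we may take it positive there. Hence the closed convex cone spanned by $\mathfrak f$ projects to a convex body $\mathcal K$. By invariance of domain, $\mathfrak f$ is an embedding onto an open subset $\Sigma$ of $\partial\mathcal K$.

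Conversely, suppose that an open part of the boundary of a convex body has definite second fundamental form. No segment of the boundary can end on it, so each of its tangent planes meets it only once.

Choose $P\in\partial\mathcal K\setminus\Sigma$, first deleting a point if $\Sigma$ is an ovaloid, and a plane $\pi$ supporting $\mathcal K$ at $P$. For the reason just given, $\Sigma$ misses $\pi$ and no tangent plane of $\Sigma$ contains $P$. Take a positively oriented affine chart in which $\pi$ is at infinity and $P$ is the upward vertical direction. We call such a chart *adapted*. In it, $\mathcal K$ is the epigraph of a convex function $u:\mathbb R^2\to(-\infty,\infty]$, and $\Sigma$ is the graph of $u$ over an open set $V$ on which
$$G:=\nabla^2u>0 .$$
Here and below, $\nabla^j$ denotes ordinary derivatives. The changes $x\mapsto Ax+b$ and $u\mapsto cu+(\text{affine function})$, with $\det A>0$ and $c>0$, are called *normalizations*.

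**Definition.** *A function is admissible if it is locally of class $C^2\cap W^{3,2}$ and has positive definite Hessian. An alteration of $u$ in a compact set $B\subset V$ is an admissible function which equals $u$ off $B$.*

Admissibility of a surface does not depend on the chart. Since convexity of a function is a local condition, an alteration again bounds a convex body. This body agrees with $\mathcal K$ near every point of $\partial\mathcal K$ which is not on the graph over $B$.

Let $\mathcal P$ be the space of positive definite symmetric $2\times2$ matrices, with the $\mathrm{GL}(2,\mathbb R)$-invariant metric $\operatorname{tr}\big((G^{-1}dG)^2\big)$. It is the Riemannian product of a line, with coordinate $\log\det G$, and a hyperbolic plane $\mathbb H^2$, whose metric of curvature $-1$ enters with a factor $2$. Let $\omega$ be the area form of $\mathbb H^2$, pulled back to $\mathcal P$. At the identity, $\omega=\frac12d(G_{11}-G_{22})\wedge dG_{12}$.

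The Hessian is both a map $G:V\to\mathcal P$ and a Riemannian metric $g$ on $V$, in the conformal class of the second fundamental form. Write $dA$ and $K$ for the area element and curvature of $g$. Let $T=d\log\det G$ be the $g$-trace of $\nabla^3u$, and let $\Phi$ be its trace-free part. With norms taken with respect to $g$, we have $|dG|^2=|\nabla^3u|_g^2$ and
$$|dG|^2=|\Phi|^2+\tfrac34|T|^2,\qquad 8K=|dG|^2-|T|^2,\qquad K\,dA=-\tfrac12G^*\omega. \tag{1}$$
It suffices to check these at a point where $G=I$. The Christoffel symbols of $g$ of the first kind are $\frac12u_{ijk}$, so at such a point
$$4K=u_{112}^2+u_{122}^2-u_{111}u_{122}-u_{112}u_{222},$$
and (1) follows by expansion. Eliminating $K$ and $T$ gives
$$|dG|^2\,dA=4|\Phi|^2\,dA+12\,G^*\omega. \tag{2}$$
This identity is algebraic in the $3$-jet of $u$, so it holds almost everywhere for admissible $u$.

Now let $z$ be a conformal coordinate, so that $g=e^{2\lambda}|dz|^2$ and $G(x_z,x_z)=0$. Differentiating the last equation gives $p=-e^{-2\lambda}\nabla^3u(x_z,x_z,x_z)$. Therefore $|\Phi|^2dA=16|p|^2d^2z$, that is, $L=\int|\Phi|^2dA$.

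**Definition.** *The energy of $u$ on $B$ is $E(u;B)=\int_B|dG|^2\,dA$.*

The energy is invariant under normalizations. Since $\omega$ is exact, (2) shows that *an alteration changes $E$ by four times the amount by which it changes $L$*.

In fact $\omega$ has a primitive $\theta$ of hyperbolic norm one, namely $\pm dx/y$ in the half-plane model. This gives a local bound for $E$ without any boundary information.

**4. Lemma.** *For any compactly supported Lipschitz function $\eta$,*
$$\int\eta^2|dG|^2dA\le8\int\eta^2|\Phi|^2dA+288\int|d\eta|^2dA .$$

*Proof.* Multiply (2) by $\eta^2$ and integrate. Since $|G^*\theta|\le|dG|/\sqrt2$, the last term is
$$-24\int\eta\,d\eta\wedge G^*\theta\le\tfrac12\int\eta^2|dG|^2dA+144\int|d\eta|^2dA. \qquad\triangleleft$$

## 3. The conformal factor

Throughout this section the functions $u$ and $u_k$ are smooth. A *conformal parametrization* is an orientation-preserving embedding $x:D_R\to V$ with $x^*g=e^{2\lambda}|dz|^2$. We write $E(D_r)$ for $E(u;x(D_r))$. By conformal invariance, this is the Dirichlet energy of $G\circ x$ for the flat metric.

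We begin with a Wente inequality. For its relation to the isoperimetric inequality, compare Topping [31].

**5. Lemma.** *If $x$ is smooth on $\bar D_R$, then $\lambda=\lambda_0+h$, where $h$ is harmonic, $\lambda_0$ vanishes on $\partial D_R$, and $|\lambda_0|\le E(D_R)/16$.*

*Proof.* Take $R=1$, and let $h$ be the harmonic extension of the boundary values of $\lambda$. Since $-\Delta\lambda\,d^2z=K\,dA$, Green's formula and (1) give
$$\lambda_0(0)=-\frac1{4\pi}\int_0^1\Big(\int_{D_r}G^*\omega\Big)\frac{dr}r .$$
Let $l$ be the length of the curve traced in $\mathbb H^2$ by $G$ along $\partial D_r$. In geodesic polar coordinates $(s,\vartheta)$ about a point of this curve, $\omega=d\big((\cosh s-1)\,d\vartheta\big)$. On the curve this primitive has norm $\tanh(s/2)\le l/4$. Hence
$$\Big|\int_{D_r}G^*\omega\Big|\le\frac{l^2}4\le\frac{\pi r}4\int_{\partial D_r}|dG|^2,$$
where the last integral uses the flat metric. So $|\lambda_0(0)|\le E(D_1)/16$. Other points are handled by composing with an automorphism of the disc. $\triangleleft$

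Put $\sigma=\operatorname{dist}_{\mathcal P}(G,I)$, so that $\|G^{\pm1}\|\le e^\sigma$ and $|d\sigma|\le|dG|$. Integrating $|dG|$ along segments shows that the mean of $\operatorname{dist}(G(z),G(z'))$ over $D_R\times D_R$ is at most $CE(D_R)^{1/2}$. A linear change of $x$ moves a suitable value $G(z')$ to $I$ and does not affect $\lambda$. So we can always normalize to have
$$\text{mean of }\sigma\text{ over }D_R\ \le\ C\,E(D_R)^{1/2}. \tag{3}$$

**Definition.** *A conformal parametrization is $\Lambda$-normal if $E(D_R)$, $\sup|\lambda|$ and the mean of $\sigma$ are all at most $\Lambda$.*

We write $B_r$ for Euclidean discs in the $x$-plane.

**6. Lemma.** *Let $x:D_R\to V$ be $\Lambda$-normal. For each $q<\infty$, the function $e^\sigma$ is bounded in $L^q(D_R)$ and in $L^q(x(D_R))$. Moreover, $x$ is Hölder continuous with exponent $\frac12$, and whenever $D_r(z)\subset D_R$,*
$$B_{cr^2}(x(z))\subset x(D_r(z))\subset B_{Cr^{1/2}}(x(z)). \tag{4}$$
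*All constants depend only on $\Lambda$, $R$ and $q$.*

*Proof.* The function $\sigma$ is bounded in $W^{1,2}(D_R)$, so the first bound is Trudinger's inequality [11]. The Jacobian matrix of $x$ is
$$J=e^\lambda G^{-1/2}Q,\qquad Q\text{ a rotation}, \tag{5}$$
so $\|J^{\pm1}\|\le e^{\Lambda+\sigma/2}$. The second bound follows by change of variables.

It also follows that the derivatives of $x$ and of $x^{-1}$ are bounded in $L^4$. Morrey's inequality for $x$ gives the Hölder bound and the second inclusion.

Let $B_s(x(z))$ be the largest disc about $x(z)$ in $x(D_r(z))$. On it, Morrey's inequality gives $|x^{-1}-z|\le Cs^{1/2}$. If $Cs^{1/2}<r$, the closed disc would lie in the open set $x(D_r(z))$, contrary to maximality. So $s\ge cr^2$. $\triangleleft$

**7. Lemma.** *Let $x_k:D_R\to\mathbb R^2$ be $\Lambda$-normal parametrizations for functions $u_k$. Suppose that $x_k(0)$ is bounded, as are the values of $u_k$ and $\nabla u_k$ there. Then the following hold along a subsequence.*

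*(a) $x_k$ converges uniformly to an embedding $x$ with open image $V$. Each compact subset of $V$ lies in $x_k(D_R)$ for large $k$, and $x_k^{-1}\to x^{-1}$ uniformly on it.*

*(b) $u_k\to u$ in $W^{2,q}_{\rm loc}(V)$ for all $q<\infty$, and weakly in $W^{3,s}_{\rm loc}(V)$ for $1<s<2$. The Hessian $G$ of $u$ is positive almost everywhere, and $G_k^{-1}\to G^{-1}$ in $L^q_{\rm loc}(V)$.*

*(c) $E$ and $L$ are lower semicontinuous. This remains true if the densities are multiplied by uniformly convergent, non-negative weights supported in a fixed compact subset of $V$.*

*(d) If the energies and the means of $\sigma_k$ tend to zero, then $G=I$, $x$ is holomorphic, and $e^{\lambda_k}\to|x'|$ in $L^2_{\rm loc}$.*

*Proof.* (a) The maps are equicontinuous. The first inclusion in (4), with injectivity of $x_k$, gives $|x_k(z)-x_k(z')|\ge c\min(|z-z'|,R-|z|)^2$. The assertions follow from this and (4).

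(b) The energy density with respect to $dx$ has the form $|N(G)\nabla^3u|^2$, where $N$ is a smooth matrix function with $\|N^{\pm1}\|\le e^{C\sigma}$. By Lemma 6 and Hölder's inequality, $\nabla^3u_k$ is bounded in $L^s$ for $s<2$. So a subsequence of $G_k$ converges almost everywhere. The $L^q$ bounds on $G_k^{\pm1}$ give the rest.

(c) We have $N(G_k)\to N(G)$ in every $L^q_{\rm loc}$. So the sequence $N(G_k)\nabla^3u_k$, which is bounded in $L^2$, converges weakly to $N(G)\nabla^3u$. The same holds after taking trace-free parts or inserting weights.

(d) Now $\sigma_k\to0$ in $W^{1,2}(D_R)$, so $G_k\to I$ in every $L^q$. By (5), $J_k-e^{\lambda_k}Q_k\to0$ in $L^2$, and so $\partial x_k/\partial\bar z\to0$ in $L^2$. Hence $x$ is holomorphic, and $J_k$ converges strongly in $L^2_{\rm loc}$ by the interior estimate for $\partial/\partial\bar z$. $\triangleleft$

It remains to control the harmonic part of $\lambda$. When $u=|x|^2/2$, the next statement is a form of Koebe's distortion theorem. We prove it by a Zalcman-type rescaling.

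**8. Proposition.** *If $x:D_1\to V$ is a conformal parametrization with $E(D_1)\le\Lambda$, then the oscillation of $\lambda$ on $D_r$, $r<1$, is bounded in terms of $\Lambda$ and $r$.*

*Proof.* Shrinking the disc, we may assume that $x$ is smooth on $\bar D_1$. By Lemma 5 it suffices to bound $(1-|z|)|\nabla h|$ in terms of $\Lambda$.

Suppose that the maxima of this function tend to infinity along some sequence. Centre $z$ at a maximum point, and rescale it so that $|\nabla h_k(0)|=1$. Then $|\nabla h_k|\le2$ on discs exhausting $\mathbb C$. By Liouville's theorem, after a rotation and along a subsequence, $\nabla h_k\to\nabla\operatorname{Re}z$ locally uniformly.

Among any $n$ disjoint discs of radius $n$, one carries energy at most $\Lambda/n$. So, after translations and a diagonal argument, we may assume in addition that $E(D_{R_k})\to0$ for some $R_k\to\infty$.

Lemma 5 on $D_{R_k}$ gives $\lambda_k=h_k'+o(1)$ with $h_k'$ harmonic. The harmonic function $h_k'-h_k$ is uniformly bounded on $D_{R_k}$, so its gradient tends to zero on compact sets. After scaling $u_k$, we therefore have $\lambda_k\to\operatorname{Re}z$ uniformly on $D_4$.

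Normalize by (3) and apply Lemma 7. The limit is a holomorphic embedding $x$ of $D_4$ with $|x'|=e^{\operatorname{Re}z}$. Thus $x=ae^z+b$, and $x(i\pi)=x(-i\pi)$. This is a contradiction. $\triangleleft$

*Proof of Theorem 3.* In adapted charts, write $\mathfrak f_k=(x_k,u_k\circ x_k)$. Lemma 4, whose last integral is conformally invariant, bounds $E(D_r)$ for each $r<R$. Proposition 8 then bounds the oscillation of $\lambda_k$ on each $D_r$.

Normalize so that $\lambda_k(0)=0$, $x_k(0)=0$, $u_k(0)=0$ and $\nabla u_k(0)=0$, and so that (3) holds on one fixed disc. By Poincaré's inequality, (3) then holds on every larger $D_r$, with a constant depending on $r$. So on each such $D_r$ the $x_k$ are $\Lambda$-normal, with $\Lambda$ independent of $k$. Lemma 7 and a diagonal argument finish the proof. $\triangleleft$

## 4. The variational problem

The main difficulty in constructing comparison functions is to keep them convex, since $W^{3,2}$ does not embed in $C^2$. We gain the missing half derivative by working from a well-chosen circle.

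The map sending a function to its value and first two normal derivatives on the unit circle,
$$W^{7/2,2}(B_1)\to W^{3,2}\times W^{2,2}\times W^{1,2},$$
has a bounded right inverse [17]. Moreover, $W^{7/2,2}(B_1)$ embeds in $C^2(\bar B_1)$. So we have the following extension property.

> (Ext) Let $w$ be smooth near the unit circle, and let its derivatives of order at most three have norm at most $\eta$ in $L^2(\partial B_1)$. Then there is a function $W$ on $\bar B_1$ with the same $2$-jet as $w$ along the circle, and $\|W\|_{C^2}+\|W\|_{W^{3,2}}\le C\eta$.

**9. Lemma.** *For each $m$ there are $\varepsilon>0$ and $C$ with the following property. Let $u$ be smooth and admissible near $\bar B_2$. Suppose that $\sigma\le m$ on at least half of the annulus $B_2\setminus B_1$, and that $e=E(u;B_2\setminus B_1)\le\varepsilon$. Then, for some $s\in(1,2)$, there is an alteration $v$ of $u$ in $\bar B_s$ with $E(v;B_s)\le Ce$.*

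*Proof.* Where $\sigma\le m+1$, the energy density is comparable to the Euclidean $|\nabla^3u|^2$. The radii $s$ for which $\partial B_s$ meets $\{\sigma\le m\}$ form a set of measure at least $3/8$. For one of them,
$$\int_{\partial B_s\cap\{\sigma\le m+1\}}|\nabla^3u|^2\le Ce .$$
Follow this circle from a point $x_0$ at which $\sigma\le m$. As long as $\sigma\le m+1$, the path traced by $G$ has length at most $C\sqrt e$. If $\varepsilon$ is small, the circle therefore never leaves $\{\sigma\le m+1\}$, and the displayed bound holds for the whole circle.

Let $u_*$ be the quadratic Taylor polynomial of $u$ at $x_0$. Integrating along the circle shows that (Ext) applies, on $\partial B_s$, to $w=u-u_*$ with $\eta=C\sqrt e$. Put $v=u_*+W$ in $B_s$. Its Hessian is within $C\sqrt e$ of $G(x_0)$, hence positive, and $E(v;B_s)\le C\int|\nabla^3W|^2\le Ce$. $\triangleleft$

The usual hole-filling argument now gives decay of the energy.

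**10. Proposition.** *Let $u$ be smooth, and let $x:D_R\to V$ be a conformal parametrization with $E(D_R)\le\Lambda$ and $|\lambda|\le\Lambda$. Suppose that no alteration in a solid ellipse contained in $x(D_R)$ lowers $E$ by more than $\delta$. Then*
$$E(D_r)\le C\big((r/R)^\beta E(D_R)+\delta\big),\qquad r\le R,$$
*where $C$ and $\beta>0$ depend only on $\Lambda$.*

*Proof.* Scaling $z$ and $u$ together leaves $\lambda$ unchanged, so we may take $R=1$. Normalize by (3), with $x(0)=0$. By (4) there are $a>0$ and $t\in(0,1)$, depending only on $\Lambda$, such that
$$x(D_t)\subset B_a,\qquad \bar B_{2a}\subset x(D_1).$$
By Lemma 6, $\sigma\le m(\Lambda)$ on at least half of $B_{2a}\setminus B_a$.

Put $e=E(D_1)-E(D_t)$. If $e\le\varepsilon$, Lemma 9, rescaled by $a$, gives $E(D_t)\le Ce+\delta$. If $e>\varepsilon$, then $E(D_t)\le(\Lambda/\varepsilon)e$. In either case,
$$E(D_t)\le\kappa E(D_1)+\delta,$$
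with $\kappa=\kappa(\Lambda)<1$. The hypotheses pass to $D_t$ with the same $\Lambda$ and $\delta$, so we may iterate. $\triangleleft$

**11. Proposition.** *Let $u_k\to u$ as in Lemma 7. Suppose that, locally uniformly in $y\in V$ and for all small $r$,*
$$E(u_k;B_r(y))\le C(r^\beta+\delta_k),\qquad\delta_k\to0, \tag{6}$$
*where $0<\beta<1$. Then $u$ is admissible, $G$ is Hölder continuous, and locally*
$$\int_{B_r}|\nabla^3u|^2\le Cr^\beta. \tag{7}$$

*Proof.* By Hölder's inequality and Lemma 6, for any $q>2$,
$$\int_{B_r}|\nabla\sigma_k|\le E(u_k;B_r)^{1/2}\,\|e^{C\sigma_k}\|_{L^2(B_r)}\le C_q(r^\beta+\delta_k)^{1/2}r^{1-2/q}.$$
Take $q=8/\beta$ and let $k\to\infty$. This gives $\int_{B_r}|\nabla\sigma|\le Cr^{1+\beta/4}$, so $\sigma$ is continuous by Morrey's lemma [11, Theorem 7.19].

Thus $G$ takes values locally in a compact subset of $\mathcal P$. Now (7) follows from (6) and lower semicontinuity, and Morrey's lemma applies to $G$. $\triangleleft$

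For higher regularity we use the linear theory of strongly elliptic equations of divergence form [1], [21, Chapter 6], [28]. On a smooth bounded domain, let $w\in W^{3,2}_0$ satisfy
$$\int a(\nabla^3w,\nabla^3\varphi)=\int F\cdot\nabla^3\varphi$$
for all test functions $\varphi$, where $a$ is a uniformly positive definite form. If $a$ is continuous up to the boundary and $F\in L^q$ with $2\le q<\infty$, then $w\in W^{3,q}$. If $a$ and $F$ are $C^{j,\alpha}$ up to the boundary, then $w$ is $C^{j+3,\alpha}$ up to the boundary. The corresponding interior statements need no boundary condition.

**12. Proposition.** *Let $u$ be admissible, satisfy (7), and minimize $E$ among alterations in small discs. Then $u$ is real analytic. If moreover $u$ equals a smooth function $u_0$ outside a smooth bounded domain $\Omega$, then the same conclusion holds in $\Omega$, and $u\in C^\infty(\bar\Omega)$, provided only that $u$ minimizes among alterations in $\bar\Omega$.*

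*Proof.* Write $E=\int a(G)(\nabla^3u,\nabla^3u)\,dx$. Small smooth variations remain admissible, so
$$\int a(G)(\nabla^3u,\nabla^3\varphi)=\int b\cdot\nabla^2\varphi,\qquad b=-\tfrac12a'(G)(\nabla^3u,\nabla^3u).$$
Restrict $b$ to the bounded domain under consideration, and write $b=-\operatorname{div}F$ by means of the Newtonian potential. The right side becomes $\int F\cdot\nabla^3\varphi$.

Put $m_j(x)=\int_{B_{2^{-j}}(x)}|b|$. Then $|F|\le C+C\sum_{j\ge0}2^jm_j$. We have $\|m_j\|_1\le C4^{-j}$ and, by (7), $\|m_j\|_\infty\le C2^{-j\beta}$. So the series converges in $L^q$ as soon as $2/q+\beta(1-1/q)>1$, which holds for some $q>2$. The linear theory, applied to $w=u-u_0$ in the boundary case, gives $\nabla^3u\in L^q$.

If $\nabla^3u\in L^q$ with $2<q<4$, then $b\in L^{q/2}$, so $F$ and $\nabla^3u$ lie in $L^{2q/(4-q)}$. After finitely many steps we reach an exponent greater than $4$. Then $F$ is Hölder continuous and $u\in C^{3,\alpha}$. From there on, each application of the Schauder theory gains a derivative.

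Finally, the Euler–Lagrange equation is analytic and elliptic, its principal symbol being a non-zero multiple of $|\zeta|_g^6$. Its smooth solutions are therefore analytic [21, §6.7]. $\triangleleft$

## 5. Implications

We now prove the two existence theorems. In each case we must show that a minimizing sequence does not degenerate, and verify (6).

### 5.1 The Plateau problem

Take an adapted chart with $P\in O\setminus\Sigma_0$. Then $O\setminus\{P\}$ is the graph of a smooth admissible function $u_0$ on $\mathbb R^2$, and $\Sigma_0$ lies over the closure of a smooth bounded domain $\Omega$. The competitors in Theorem 1 are exactly the alterations of $u_0$ in $\bar\Omega$. By (2), we may minimize $E$ instead of $L$.

Changing $u_0$ far from $\Omega$ does not affect the problem. If $\bar\Omega\subset B_R$, take a regularized maximum of $u_0$ and $a(|x|^2-(R+1)^2)$ on $B_{R+2}$, with $a$ large, and continue it by the quadratic function. After scaling and enlarging $R$, we may thus assume that $G_0=I$ off $B_R$.

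For any competitor $u$, the difference $u-u_0$ can be approximated in $C^2\cap W^{3,2}$ by functions in $C_c^\infty(\Omega)$. So there are smooth competitors $u_k$ whose energies exceed the infimum by $\delta_k\to0$. Their total energies on $\mathbb R^2$ are bounded by some $\Lambda$.

*Compactness.* The metric $g_k$ is Euclidean off $B_R$. So it has a global conformal coordinate $z=x+O(1/|x|)$, holomorphic for $|x|>R$. Let $x_k:\mathbb C\to\mathbb R^2$ be its inverse.

Since $\lambda_k\to0$ at infinity, Lemma 5 on large discs gives $|\lambda_k|\le\Lambda/16$. By the classical bound for univalent functions on the exterior of a disc, $B_R\subset x_k(\bar D_{2R})$. Thus $\sigma_k=0$ on $D_{4R}\setminus\bar D_{2R}$, and Poincaré's inequality bounds its mean over $D_{4R}$.

So the $x_k$ are normal on $D_{4R}$, with a uniform constant and without any normalization. The $u_k$ are convex and equal $u_0$ off $\Omega$, so they are locally uniformly Lipschitz. Lemma 7 provides a limit $u$ on an open set containing $\bar\Omega$, with $u=u_0$ off $\Omega$.

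*Decay at the boundary.* Near a point of $\partial\Omega$, choose smooth coordinates $y$ in which $\Omega=\{y_2>0\}$. Let $B'_r$ be the discs about $y=0$, and put
$$e=E(u_k;B'_{2r}\setminus B'_r)+r^2 .$$
We claim that, for small $r$,
$$E(u_k;B'_r)\le Ce+\delta_k. \tag{8}$$
As in Proposition 10, we may assume that $e$ is small.

Every circle $\partial B'_s$ meets the region where $G_k=G_0$. So the first part of the proof of Lemma 9 gives $s\in(r,2r)$ with $r\int_{\partial B_s'}|\nabla^3u_k|^2\le Ce$. The function $w=u_k-u_0$ vanishes for $y_2\le0$. Integrating along the circle, we find there
$$|\nabla^jw|\le Cr^{2-j}\sqrt e,\quad j=0,1,2,\qquad r\int_{\partial B'_s}|\nabla^3w|^2\le Ce .$$
By the chain rule, the same bounds hold for derivatives with respect to $y$. So (Ext), applied to $s^{-2}w(sy)$, gives an extension $W$ to the unit disc with $\eta=C\sqrt e$.

We must correct $W$ so that it vanishes for $y_2\le0$. Its $2$-jet vanishes along the lower semicircle. Hence its restriction to the lower half-disc extends by zero to a function $W_-$ of class $C^2\cap W^{3,2}$ on the closed lower half-plane. For $y_2>0$, set
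$$W_-(y_1,y_2)=6W_-(y_1,-y_2)-8W_-(y_1,-2y_2)+3W_-(y_1,-3y_2).$$
The result is of class $C^2\cap W^{3,2}$ on the plane and vanishes off the unit disc. Therefore $W-W_-$ has the same boundary $2$-jet as $W$, obeys the same bounds up to a constant, and vanishes for $y_2\le0$.

In $B'_s$, replace $u_k$ by $u_0+s^2(W-W_-)(y/s)$. The Hessian of this function is within $C\sqrt e$ of $G_0$, so it defines a competitor. Its energy in $B'_s$ is at most $Ce$, which proves (8).

From (8) we get $E(u_k;B'_r)\le\kappa E(u_k;B'_{2r})+r^2+\delta_k$ with $\kappa<1$. By iteration and compactness of $\partial\Omega$, (6) holds for discs centred on $\partial\Omega$. We choose its exponent $\beta<1$ small enough to serve in Proposition 10 as well.

*Decay everywhere.* Let $x_k(z)\in\Omega$, and let $r_0$ be the distance from $z$ to $x_k^{-1}(\partial\Omega)$. For $r\ge r_0$, the disc $D_r(z)$ lies in a disc of radius $2r$ centred on $x_k^{-1}(\partial\Omega)$. So (4) and the boundary estimate give
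$$E(D_r(z))\le C(r^{\beta/2}+\delta_k).$$
Proposition 10, applied on $D_{r_0}(z)$, extends this inequality to $r<r_0$. The first inclusion in (4) converts it into (6), with exponent $\beta/4$, at all points of $\Omega$. A disc centred outside $\Omega$ either misses $\Omega$ or lies in a disc of twice the radius centred on $\partial\Omega$, so (6) holds there too.

By Proposition 11, $u$ is a competitor, and by Lemma 7(c) it is a minimizer. Proposition 12 completes the proof of Theorem 1. $\triangleleft$

### 5.2 Equivariant surfaces

We minimize $L$ over admissible $\rho$-surfaces. The scheme for controlling the conformal structure goes back to Schoen–Yau [27] and Labourie [16]. We use the collar lemma, Mumford's compactness theorem and standard facts on Teichmüller space, for which see [9].

*Equivariant alterations.* Let $\Sigma$ be a $\rho$-surface. Alter it, in an adapted chart with data $(P,\pi)$, over a disc whose graph is disjoint from its translates. Make the corresponding alteration on every translate. We claim that the result is a $\rho$-surface.

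The body $\mathcal K$ is invariant, and the first alteration does not change it near $\rho(\gamma)P$. So the new body is still supported there by $\rho(\gamma)\pi$. It is thus an epigraph in the translated chart, and the alteration on the translate again produces a convex body. Any two points of the final surface lie on the boundary of a body obtained by two such steps. Hence the tangent plane at one of them misses the other, as claimed.

In particular, we can smooth an admissible $\rho$-surface by mollifying equivariantly in finitely many discs, changing $L$ arbitrarily little. So there is a minimizing sequence of smooth $\rho$-surfaces $\Sigma_k$. Their quotients are marked Riemann surfaces $X_k$, which we equip with their hyperbolic metrics. Let $\Lambda$ bound their projective areas.

We shall twice use the following remark. Let $\mathfrak g_k\to\mathfrak g$ be the converging maps of Theorem 3. Suppose that $\mathfrak g_k\circ t_k=T_k\mathfrak g_k$, where the $t_k$ converge to an automorphism $t$ of the domain and the $T_k$ are projective transformations. Then *$T_k$ converges to a projective transformation $T$ with $\mathfrak g\circ t=T\mathfrak g$.* Indeed, no open piece of $\mathfrak g$ is planar, because $G>0$ almost everywhere. So there are five points which both $\mathfrak g$ and $\mathfrak g\circ t$ send to projective frames, and these frames determine $T_k$ continuously.

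*No geodesic is pinched.* Suppose that the $X_k$ have closed geodesics of length tending to zero, represented by $\gamma_k\ne1$. Their collars are conformal to flat cylinders of circumference $1$ and unbounded height.

Along a subsequence, we may choose $n_k\to\infty$ so that the collar contains $n_k^2$ disjoint cylinders of height $2n_k$. One of them has projective area at most $\Lambda/n_k^2$. Lifting it, we obtain conformal parametrizations $\mathfrak f_k:D_{n_k}\to\Sigma_k$ with
$$\mathfrak f_k(z+1)=\rho(\gamma_k)\mathfrak f_k(z),\qquad L(D_{n_k})\le3\Lambda/n_k .$$
Lemma 4, with a logarithmic cut-off, gives $E(D_r)\to0$ for each $r$.

Apply Theorem 3 and Lemma 7(d). In the limit $u=|x|^2/2$, and $x$ is an injective entire function, hence affine. So the limit is a paraboloid on which $z\mapsto z+1$ acts by a unipotent projective transformation. By the remark, conjugates of $\rho(\gamma_k)$ converge to it, and $\ell(\gamma_k)\to0$.

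This is impossible. Since $\rho$ is displacing and the powers of any $\gamma\neq1$ are pairwise non-conjugate, $\ell(\gamma)>0$. The displacing property then gives $\inf_{\gamma\ne1}\ell(\gamma)>0$.

*The markings are bounded.* By Mumford's theorem, along a subsequence there are automorphisms $\phi_k$ of $\Gamma$ induced by orientation-preserving homeomorphisms, Fuchsian representations $j_k$ converging to a cocompact one $j$, and conformal parametrizations $\mathfrak f_k:D_1\to\Sigma_k$, such that
$$\mathfrak f_k\circ j_k(\gamma)=\rho(\phi_k\gamma)\,\mathfrak f_k .$$
Each $D_r$, $r<1$, covers $X_k$ with bounded multiplicity. So Theorem 3 applies, and $A_k\mathfrak f_k\to\mathfrak f$. By the remark, and after passing to a subsequence to fix signs,
$$A_k\,\rho(\phi_k\gamma)\,A_k^{-1}\to\rho_\infty(\gamma),\qquad \mathfrak f\circ j(\gamma)=\rho_\infty(\gamma)\,\mathfrak f ,$$
for a representation $\rho_\infty$ in $\mathrm{SL}(4,\mathbb R)$.

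In particular, $\ell(\phi_k\gamma)$ is bounded for each $\gamma$. So $\phi_k\gamma$ lies in finitely many conjugacy classes, and has bounded length in a fixed hyperbolic metric on $S$. The pull-backs of this metric by the $\phi_k$ therefore stay in a compact subset of Teichmüller space. By proper discontinuity, the $\phi_k$ represent finitely many mapping classes.

Along a subsequence they differ from a fixed automorphism by inner ones. Absorbing the former into $j_k$, and the latter into $\mathfrak f_k$ and $A_k$, we may assume $\phi_k=\mathrm{id}$.

The conjugacy class of a reductive representation under $\mathrm{SL}(4,\mathbb R)$ is closed [24]. Hence $\rho_\infty=A\rho A^{-1}$ for some $A\in\mathrm{SL}(4,\mathbb R)$.

*The limit.* Write $\mathfrak f=(x,u\circ x)$ and $V=x(D_1)$. Every point of $D_1$ lies in a disc which embeds in $X_k$ for all large $k$. There, by equivariant alteration and (2), the hypothesis of Proposition 10 holds for $u_k$ with $\delta_k\to0$. Together with (4), this gives (6). So $u$ is admissible on $V$ and satisfies (7).

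The inequality
$$u(x')\ge u(x)+\nabla u(x)\cdot(x'-x),\qquad x,x'\in V,$$
holds for the $u_k$ and passes to the limit. It is strict for $x\ne x'$. Otherwise the supremum of the tangent planes, a convex function extending $u$, would be affine on $[x,x']$, contrary to $G(x)>0$. Thus $\mathfrak f$ is convex, and $A^{-1}\mathfrak f$ is an admissible $\rho$-surface.

Choose a non-negative $\chi\in C_c(D_1)$ with $\sum_\gamma\chi\circ j(\gamma)=1$. The functions $\chi_k=\chi/\sum_\gamma\chi\circ j_k(\gamma)$ converge uniformly to $\chi$, and the projective area of $X_k$ is the integral of the area density with weight $\chi_k$. By Lemma 7(a) and (c), $A^{-1}\mathfrak f$ has least area. By equivariant alteration and Proposition 12, it is analytic and projectively minimal. This proves Theorem 2. $\triangleleft$

## 6. Applications

We end by describing the representations to which Theorem 2 applies, and by identifying the minimizers in two classical cases.

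### 6.1 Convex cocompact representations

Let $\rho$ be the holonomy of a properly convex projective structure on $S\times[0,1]$ with strictly convex boundary. Such representations are called *convex cocompact*, and they form an open set [6].

The boundary can be made smooth with definite second fundamental form [6, §8]. Its two components then lift to $\rho$-surfaces, one for each orientation of $S$. Moreover, $\rho$ is projective Anosov [8], and hence displacing [12]. Combining Theorem 2 with the main theorem of [4], we obtain:

**13. Theorem.** *Let $\rho:\pi_1S\to\mathrm{SL}(4,\mathbb R)$ be reductive and convex cocompact. For each orientation of $S$ there is a real analytic $\rho$-surface of least projective area. Its congruence of Lie quadrics is a $\rho$-equivariant conformal harmonic map into the pseudo-Riemannian symmetric space of ellipsoids in $\mathbb{RP}^3$.*

For a quasi-Fuchsian representation in $\mathrm{SO}(3,1)$, the two components of the domain of discontinuity have $L=0$, and so are minimizers. If the representation is not Fuchsian it is irreducible, so the theorem applies to all nearby representations in $\mathrm{SL}(4,\mathbb R)$. In this sense the minimizers extend the conformal boundary of a quasi-Fuchsian manifold to convex projective geometry.

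### 6.2 Affine spheres

We need the Euler–Lagrange equation in affine terms. It is known (compare [25]), but our energy gives a short derivation.

Let $u^{ij}$ be the inverse of $G$, let $U^{ij}$ be its divergence-free cofactor matrix, and put $\psi=(\det G)^{-1/4}$. By (1), up to a null Lagrangian,
$$E=\int|T|^2dA=16\int U^{ij}\psi_i\psi_j\,dx .$$
Let $s_1,s_2$ be the eigenvalues of $G^{-1}\nabla^2\psi$, and put $\tau=s_1+s_2$. A variation $\varphi$ of $u$ changes $\psi$ by $-\frac14\psi u^{ij}\varphi_{ij}$. Using
$$(\psi_1^2)_{22}-2(\psi_1\psi_2)_{12}+(\psi_2^2)_{11}=-2\det\nabla^2\psi,$$
we find the Euler–Lagrange equation $U^{ij}(\psi\tau)_{ij}=4\det\nabla^2\psi$. Equivalently,
$$\psi u^{ij}\tau_{ij}+2u^{ij}\psi_i\tau_j=-(s_1-s_2)^2 .$$

Now pass to the Legendre transform of $u$. This preserves $g$ and replaces $G$ by $G^{-1}$, so it preserves $E$. The new graph has Blaschke metric $\psi^{-1}g$ and conormal $\psi^{-1}(-x,1)$. The horizontal part of its affine normal is therefore $-\nabla\psi$, and its affine principal curvatures are $s_1,s_2$. The left side of the last equation is the Blaschke Laplacian of $\tau$.

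Every surface with definite second fundamental form arises locally in this way. So in any affine chart, the affine mean curvature $H$ of a projectively minimal one satisfies
$$\Delta H=-\tfrac12(s_1-s_2)^2. \tag{9}$$

**14. Proposition.** *If $\rho$ takes values in $\mathrm{SL}(3,\mathbb R)\ltimes\mathbb R^3$, then every smooth projectively minimal $\rho$-surface is a hyperbolic affine sphere, whose centre is fixed by $\rho$.*

*Proof.* We first show that the surface $\Sigma$ misses the invariant plane $\pi$ at infinity. A point of tangency with $\pi$ would be fixed by $\Gamma$, which is impossible. If $\Sigma$ met $\pi$ transversally, $\Gamma$ would act properly, hence cocompactly, on the plane convex domain $\pi\cap\operatorname{int}\mathcal K$. Its action on the boundary of that domain would then be conjugate to its action on its Gromov boundary [2]. But this action would be proper on the non-empty open subset $\Sigma\cap\pi$, which is again impossible.

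So $H$ descends to $S$. Integrating (9) gives $s_1=s_2$, and $H$ is constant. The curvature of the Blaschke metric is $H$ plus the non-negative Pick invariant [3], so $H<0$ by Gauss–Bonnet. Thus $\Sigma$ is a hyperbolic affine sphere, and its centre is invariant. $\triangleleft$

Let $\rho:\Gamma\to\mathrm{SL}(3,\mathbb R)$ be the holonomy of a convex projective structure on $S$. As a representation in $\mathrm{SL}(4,\mathbb R)$ it is reductive and displacing. The level sets of the characteristic function of the invariant cone, or their negatives, are $\rho$-surfaces.

Theorem 2 and Proposition 14 thus give a variational proof that $\rho$ preserves a hyperbolic affine sphere. This is the case of the Cheng–Yau theorem [5] used by Labourie [15] and Loftin [18]. They also show that *this affine sphere has the least projective area among all $\rho$-surfaces*.

### 6.3 The need for reductivity

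Let $\rho$ take values in $\mathrm{SO}(2,1)\ltimes\mathbb R^3$, with Fuchsian linear part and with a small translation cocycle which is not a coboundary. It has the same eigenvalues as its linear part, so it is displacing.

An equivariant perturbation of the hyperboloid is a complete, spacelike, locally convex surface in Minkowski space. It is therefore an entire convex graph [20], and so a $\rho$-surface. However, $\rho$ fixes no point of $\mathbb R^3$. By Proposition 14, there is no projectively minimal $\rho$-surface. So the hypothesis that $\rho$ be reductive cannot be removed from Theorem 2.
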